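\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Joinings of Uniformly Expanding Random Walks on Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $\mu$ be a finitely supported probability measure whose support generates a group $\Gamma$. If $\Gamma$ acts on several manifolds, then applying the same random element to all of them gives a random walk on their product. We classify the stationary measures of this walk when every factor has the following property.

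\begin{defn}
A \emph{$\Gamma$-manifold} is a closed Riemannian manifold $M$ of dimension $d\ge2$ and volume one, on which $\Gamma$ acts by volume preserving $C^\infty$ diffeomorphisms. It is \emph{uniformly expanding in all dimensions} if there are $C>0$ and $n$ such that the convolution power $\mu^{(n)}$ satisfies
$$\sum_\gamma\mu^{(n)}(\gamma)\log\|D_x\gamma(v)\|>C$$
for all $x\in M$, all $1\le k<d$ and all unit decomposable $v\in\bigwedge^kT_xM$.
\end{defn}

Elliott Smith \cite{ES} constructed such walks on every closed manifold, with generators in any prescribed open set. Her motivation was the prospect of a nonlinear version of Ratner's theorems, and the following results of Brown, Eskin, Filip and Rodriguez Hertz go part of the way.

\begin{thma}[{\cite[\S1.1]{BEFRH}}]
Let $\mu$ be finitely supported on $\mathrm{Diff}^\infty(Q)$, with $Q$ closed and connected, and let $\nu$ be an ergodic $\mu$-stationary measure. If no invariant $\nu$-measurable subbundle of $TQ$ has a negative sum of Lyapunov exponents, then $\nu$ is invariant.
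\end{thma}

\begin{thmb}[{\cite[\S1.1]{BEFRH}}]
On a connected $\Gamma$-manifold that is uniformly expanding in all dimensions, an ergodic invariant measure without zero Lyapunov exponents is finitely supported or absolutely continuous.
\end{thmb}

Surfaces were treated earlier by Brown and Rodriguez Hertz \cite{BRH} and by Chung \cite{Chung}. Zero exponents are allowed, under gap hypotheses, in \cite{BZ,BEFRH2}. In these classifications a measure is either finite or of full dimension. Ratner's theory also accounts for the measures in between, and it is conjectured in \cite[\S1.1]{BEFRH} that for symplectic walks expanding all isotropic subspaces, the hyperbolic stationary measures live on smooth submanifolds.

Products are the first place where intermediate measures must appear. A product is never uniformly expanding in all dimensions, since the volume of each factor is preserved. Its invariant measures include diagonals, graphs and correspondences, as well as relations such as $x_1+x_2+x_3=0$ on tori. Such measures have been classified in homogeneous and Teichm\"uller dynamics \cite{Ratner,BQ,BEFRH}. We classify them for nonlinear actions, in all dimensions and with no assumption on the exponents. We use one further condition on a $\Gamma$-manifold:
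\begin{equation}\tag{$*$}\label{star}
\text{$\Gamma$ preserves no probability measure on the cosphere bundle $S^*M$.}
\end{equation}
Under uniform expansion it is automatic if $\mu$ is symmetric, and the walks of \cite{ES} can be chosen to satisfy it (see Section \ref{sec:setup}).

\begin{thm}\label{thm:main}
Let $M_1,\dots,M_\ell$ be connected $\Gamma$-manifolds that are uniformly expanding in all dimensions and satisfy \eqref{star}. Every ergodic $\mu$-stationary measure $\nu$ on $Q=M_1\times\dots\times M_\ell$ is $\Gamma$-invariant, and is a smooth measure on an invariant embedded $C^\infty$ submanifold $Y\subset Q$.

More precisely, there are $I\subset\{1,\dots,\ell\}$ and an open invariant set $\Omega$ of full volume in $\prod_{i\in I}M_i$ such that the projection $Y\to\Omega$ is a finite covering and $\nu$ is the normalized lift of volume. For $i\in I$ and $j\notin I$, the derivative $\partial x_j/\partial x_i$ along $Y$ is either identically zero, or invertible and uniformly bounded together with its inverse.
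\end{thm}

The measure theoretic half of this statement holds over an arbitrary base, and does not need \eqref{star}.

\begin{thm}\label{thm:relative}
Let $N$ be a connected $\Gamma$-manifold that is uniformly expanding in all dimensions, and let $\Gamma$ act on a standard probability space $(\Xi,\mathbf m)$ preserving $\mathbf m$. Let $\rho$ be an ergodic invariant probability measure on $\Xi\times N$ that projects to $\mathbf m$. Then either $\rho=\mathbf m\times\vol$, or for some $q<\infty$ almost every conditional measure $\rho_b$ on $N$ is uniform on $q$ points.
\end{thm}

A \emph{joining} is an invariant probability measure on a product whose marginals are the volumes. We obtain the counterpart of Ratner's theorem on joinings of horocycle flows \cite{Ratner}.

\begin{cor}\label{cor:cover}
Let $M_1,M_2$ be as in Theorem \ref{thm:main}, with $\dim M_1\ge3$. Every ergodic joining other than the product is the image of the volume of a $\Gamma$-manifold $\widetilde M$, possibly disconnected, under a pair of equivariant smooth finite coverings $\widetilde M\to M_1$ and $\widetilde M\to M_2$.
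\end{cor}

\begin{cor}\label{cor:disjoint}
If the factors in Theorem \ref{thm:main} have pairwise different Lyapunov spectra with respect to volume, counted with multiplicity, then the product is their only joining.
\end{cor}

Theorem \ref{thm:main} applies in particular to the $\ell$-point motion on one manifold. It also gives the conclusion of the conjecture above for products of surfaces satisfying \eqref{star}. We do not prove the conjecture for general symplectic manifolds, and outside Corollary \ref{cor:cover} we make no claim about the closure of $Y$.

\section{Setup and Strategy}\label{sec:setup}

In Section \ref{sec:metric} we build a H\"older metric on $N$ that is the barycenter of its own pullbacks. In Section \ref{sec:reduction} we use this metric to obtain a monotonicity formula for entropy across scales, which proves Theorem \ref{thm:relative}. Section \ref{sec:finite} shows that finite fibers vary smoothly, and Section \ref{sec:proof} assembles the results.

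Several ideas are borrowed. The metric is a discrete analogue of the harmonic metrics of Corlette \cite{Corlette}. The derivatives of Gaussian mutual information are those of \cite{GSV,PP}, and the equality case is in the spirit of the Darmois--Skitovich theorem. Multiscale entropy arguments go back to work such as \cite{Hochman}. The spectral estimate in Lemma \ref{lem:holder} is a variant of one of DeWitt and Dolgopyat \cite{DD}, and the use of Lusin sets there follows Ratner. Recovering smoothness from stable directions is the idea behind Journ\'e's lemma \cite{Journe}. For surface fibers, the closest predecessor of Theorem \ref{thm:relative} is the skew product theorem \cite[Theorem 4.10]{BRH}. Theorem A is the only measure rigidity result that we use.

Every manifold is embedded isometrically in a Euclidean space, and $\dist$ denotes the Euclidean distance. We write $\gamma v$ for the natural action on vectors, covectors and their exterior powers. The symbols $\E_n,\Pro_n$ refer to an element $\gamma$ with law $\mu^{(n)}$. Constants $c,C>0$ may change from line to line.

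By iteration, uniform expansion in all dimensions is equivalent to
\begin{equation}\label{eq:UE}
\E_n\log|\gamma v|\ge cn-C\qquad(n\ge0)
\end{equation}
for unit decomposable $v$ of degree $1,\dots,d-1$. Contracting with the volume form gives \eqref{eq:UE} for decomposable covectors of these degrees. On a finite product, \eqref{eq:UE} holds for all unit vectors and covectors, as one sees from the largest component. Averaging $\mu$ with the point mass at the identity preserves \eqref{eq:UE} and the stationary measures, so we assume $\mu(1)>0$.

If $\eta$ is an invariant probability measure on $S^*M$, then $\gamma\mapsto\int\log|\gamma\xi|\,d\eta(\xi)$ is a homomorphism. Its $\mu$-mean is positive by \eqref{eq:UE}, so \eqref{star} holds when $\mu$ is symmetric. Next, any nonempty open set $\mathcal U$ of volume preserving diffeomorphisms generates a group containing all volume preserving flows. A measure on $S^*M$ invariant under these would have a smooth positive density, which is ruled out by a fixed point with derivative $\mathrm{diag}(2,\frac12,1,\dots,1)$. By compactness, finitely many elements of $\mathcal U$ already give \eqref{star}. Adding them with small weights to a measure from \cite{ES} does not destroy uniform expansion.

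In the next three lemmas, $M$ is a finite product of $\Gamma$-manifolds that are uniformly expanding in all dimensions. The first lemma is the usual Margulis function estimate; compare \cite{DK,Chung}.

\begin{lem}\label{lem:drift}
There are $\kappa,\lambda>0$ such that, for unit vectors or covectors $v$, points $x\ne x'$ and $\eta>0$,
\begin{gather*}
\Pro_n\big(|\gamma v|<e^{\lambda n}\big)\le Ce^{-\kappa\lambda n},\\
\Pro_n\big(\dist(\gamma x,\gamma x')<\min\{\eta,e^{\lambda n}\dist(x,x')\}\big)\le C(\eta^\kappa+e^{-\kappa\lambda n}).
\end{gather*}
In particular, an invariant probability measure on $M\times M$ that does not charge the diagonal gives mass at most $C\eta^\kappa$ to $\{\dist<\eta\}$.
\end{lem}

\begin{proof}
By \eqref{eq:UE} and Taylor expansion in $\kappa$, there are $n_0,\kappa$ with $\sup_v\E_{n_0}|\gamma v|^{-\kappa}<1$. Linearizing at close pairs gives
$$\E_{n_0}\dist(\gamma x,\gamma x')^{-\kappa}\le\vartheta\dist(x,x')^{-\kappa}+C$$
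for all pairs, with $\vartheta<1$. Iterate both bounds and apply Markov's inequality. For the last assertion, integrate the second estimate and let $n\to\infty$.
\end{proof}

\begin{lem}\label{lem:span}
For every large fixed $m$, independent $\gamma_1,\dots,\gamma_m$ with law $\mu^{(n)}$ satisfy
$$\max_j|\gamma_jv|\ge\tfrac12e^{\lambda n}|v|\quad\text{for all vectors and covectors $v$ at $x$}$$
with probability tending to $1$ as $n\to\infty$, uniformly in $x$.
\end{lem}

\begin{proof}
It suffices to have $\max_j|\gamma_jv|\ge e^{\lambda n}$ on a net of mesh $e^{-Cn}$ in the unit spheres. The net has at most $e^{C'n}$ points, and each fails with probability at most $(Ce^{-\kappa\lambda n})^m$.
\end{proof}

The next lemma splits a short displacement into pieces, each of which is contracted by some word. Fix $0<\theta<1/4$, and $\Lambda\ge e^\lambda$ such that words of length $n$ and their inverses have $C^2$ norm $O(\Lambda^n)$. For small $\delta$ put
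\begin{equation}\label{eq:parameters}
n=\Big\lfloor\frac{\theta\log(1/\delta)}{\log\Lambda}\Big\rfloor,\quad \varepsilon=\frac{\theta\lambda}{2\log\Lambda},\quad\text{so that}\quad\Lambda^n\le\delta^{-\theta},\quad e^{-\lambda n}\le C\delta^{2\varepsilon}.
\end{equation}
When we work in a chart, the point $x$ always ranges over a fixed compact subset of it.

\begin{lem}\label{lem:chain}
Fix a chart and $p\ge1$. Let $|v|\le\delta^{1-\varepsilon}$, and let $\gamma_1,\dots,\gamma_m$ be independent with law $\mu^{(n)}$. There are random vectors $v_j(x)$ of length at most $\delta^{1-\theta}$, constant on the cubes of a grid of side $\delta^{1-\theta}$, with the following property. For each $x$, with probability tending uniformly to $1$ as $\delta\to0$, we have $\sum_jv_j=v$ and
$$\dist\big(\gamma_jz,\gamma_j(z+tv_j)\big)\le\delta\qquad\text{whenever }|z-x|\le p\delta^{1-\theta},\ 0\le t\le p.$$
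\end{lem}

\begin{proof}
Let $x_0$ be the center of the cube of $x$. If the conclusion of Lemma \ref{lem:span} fails at $x_0$, put $v_j=0$. Otherwise, the sum of the preimages of the unit balls under the maps $D_{x_0}\gamma_j$ has support function $\sum_j|\gamma_j\xi|\ge\frac12e^{\lambda n}|\xi|$. It therefore contains the ball of radius $\frac12e^{\lambda n}$. So $v=\sum v_j$ with $|D_{x_0}\gamma_j(v_j)|\le C\delta^{1+\varepsilon}$, and $|v_j|\le\delta^{1-\theta}$ follows. The distance in question is $O(\delta^{1+\varepsilon}+\delta^{2-3\theta})$.
\end{proof}

For fixed $\gamma_j$ and bounded coefficients $c_j$, the map $x\mapsto x+\sum c_jv_j(x)$ translates each cube by a bounded multiple of its side. Hence
\begin{equation}\label{eq:multiplicity}
\text{this map sends Lebesgue measure to at most $C$ times Lebesgue measure.}
\end{equation}

\section{Constructing the Metric}\label{sec:metric}

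Let $N$ be as in Theorem \ref{thm:relative}, with dimension $d$ and Riemannian metric $S_0$. The inner products on $T_yN$ that induce the given volume form a copy of $\mathrm{SL}_d(\R)/\mathrm{SO}_d$. Its distance is $d_{\mathcal S}(P,P')=\|\log(P^{-1}P')\|$, where the norm is Hilbert--Schmidt. We use standard facts about this space and about barycenters in nonpositive curvature \cite{BH,Sturm}.

\begin{thm}\label{thm:metric}
There are a finitely supported probability measure $\pi$ on $\Gamma$ and a H\"older continuous metric $S$ on $N$, inducing $\vol$, such that at every $y$ the operators $X_\gamma(y)=\log\big(S(y)^{-1}(\gamma^*S)(y)\big)$, $\gamma\in\supp\pi$, satisfy:
\begin{enumerate}
\item $\sum_\gamma\pi(\gamma)X_\gamma(y)=0$;
\item they have no common invariant subspace other than $0$ and $T_yN$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $Z$ be a traceless symmetric operator of norm one, with eigenvalues $z_1\le\dots\le z_d$. Let $w_j$ be the wedge of its first $j$ unit eigenvectors. The Busemann function of the ray $S_0e^{tZ}$ is
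$$b_Z(P)=2\sum_{j<d}(z_{j+1}-z_j)\log|w_j|_P .$$
By \eqref{eq:UE}, a large power $\pi_0=\mu^{(n)}$ satisfies $\sum\pi_0(\gamma)b_Z(\gamma^*S_0)\ge2$ for all $y$ and $Z$.

Call a family $(P_\gamma)$ of such inner products at $y$ \emph{admissible} if $d_{\mathcal S}(P_\gamma,\gamma^*S_0)\le R$ for all $\gamma$. We claim that, for large $R$, the $\pi_0$-barycenter $P$ of any admissible family satisfies $d_{\mathcal S}(P,S_0)\le R-1$. Suppose this fails along a sequence $R\to\infty$. The variance inequality
$$d_{\mathcal S}(P,S_0)^2+\sum\pi_0(\gamma)d_{\mathcal S}(P_\gamma,P)^2\le\sum\pi_0(\gamma)d_{\mathcal S}(P_\gamma,S_0)^2\le(R+C)^2$$
gives $d_{\mathcal S}(P_\gamma,P)=O(\sqrt R)$. Along a subsequence, $y$ converges and all the $P_\gamma$ tend to the endpoint of one ray $S_0e^{tZ}$. Thus $d_{\mathcal S}(P_\gamma,S_0)\le R-b_Z(\gamma^*S_0)+o(1)$. Convexity of the distance gives $d_{\mathcal S}(P,S_0)\le R-2+o(1)$, a contradiction.

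Fix such an $R$. Put $\pi=(1-t)\pi_0+t\mu^{(n')}$, choosing first $n'$ large and then $t>0$ small. By continuity and compactness, the $\pi$-barycenter $P$ of any admissible family lies within $R$ of $S_0$.

The operators $X_\gamma=\log(P^{-1}P_\gamma)$ act irreducibly. Indeed, a proper invariant subspace and its $P$-orthogonal complement would be orthogonal for every $P_\gamma$. Unit decomposable vectors $w,w'$ representing them would then satisfy $|w|_{P_\gamma}|w'|_{P_\gamma}\le1$. Hence $|\gamma w||\gamma w'|\le e^{CR}$ on $\supp\mu^{(n')}$, which contradicts \eqref{eq:UE} for large $n'$.

The Hessian of $\frac12d_{\mathcal S}(\cdot,P_\gamma)^2$ at $P$ is at least the identity, with equality in a direction $Y$ only if $[X_\gamma,Y]=0$. A traceless symmetric $Y$ commuting with every $X_\gamma$ is zero. By compactness, the $\pi$-average of these Hessians is therefore at least $1+c$, uniformly over admissible families. Now differentiate the equation $\sum\pi(\gamma)\exp_P^{-1}P_\gamma=0$. Since $\exp_P^{-1}$ is $1$-Lipschitz, we get $|\dot P|\le(1+c)^{-1}\max|\dot P_\gamma|$.

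Let $TS$ be the pointwise $\pi$-barycenter of the metrics $\gamma^*S$. Balls are convex, so $T$ is a strict contraction, in the uniform distance, of the continuous metrics within $R$ of $S_0$. Its fixed point $S$ satisfies (1) and (2). The metrics $T^kS_0$ converge to $S$ exponentially fast, and their Lipschitz constants grow at most exponentially. So $S$ is H\"older continuous.
\end{proof}

\section{Reduction to Finite Fibers}\label{sec:reduction}

Throughout this section, $\rho=\int\delta_b\times\rho_b\,d\mathbf m(b)$ is an invariant probability measure on $\Xi\times N$, not necessarily ergodic. Thus $\rho_{\gamma b}=\gamma_*\rho_b$.

Let $\nu$ be a nonzero compactly supported finite measure on a vector space with inner product $P$, and let $X$ be a $P$-symmetric operator. For a vector $\zeta$ put
$$Z=\int\exp\big(P(\zeta,v)-\tfrac12P(v,v)\big)\,d\nu(v).$$
Dividing the integrand by $Z$ gives a probability measure. Let $\Phi$ be its covariance, viewed as a $P$-symmetric operator. Averaging over a standard Gaussian $\zeta$ for $P$, define three functions of $(\nu,P,X)$:
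$$\mathsf i=-\E\log Z,\qquad\mathsf a=\E\tr(X^2\Phi),\qquad\mathsf c=\E\|[X,\Phi]\|^2 .$$

\begin{lem}\label{lem:gauss}
Let $\nu$ be a compactly supported probability measure on $\R^d$, and put $P_{s,u}=e^sP(e^{uX}\cdot,\cdot)$. Let $\bar{\mathsf i},\bar{\mathsf a},\bar{\mathsf c}$ be the averages, over $x$ with law $\nu$, of the functions above for $P_{s,u}$ and the translate of $\nu$ by $-x$. Then
$$\partial_u\bar{\mathsf i}=\tfrac12\E\tr(X\Phi),\qquad\partial_u^2\bar{\mathsf i}=\tfrac12\partial_s\bar{\mathsf a}+\tfrac14\bar{\mathsf c},$$
where $\E$ now also averages over $x$. If $f$ is the density of $x+\zeta$, then for every vector $w$,
\begin{equation}\label{eq:fisher}
\|\partial_{Xw}f\|_{L^1}^2\le P_{s,u}(w,w)\,(\tr X^2-\bar{\mathsf a}).
\end{equation}
\end{lem}

\begin{proof}
Here $\bar{\mathsf i}$ is the mutual information of $x$ and $x+\zeta$, and $\Phi$ is the normalized conditional covariance of $x$ given $x+\zeta$. Choose coordinates with $X=\mathrm{diag}(\chi_a)$ and $P_{s,u}=\mathrm{diag}(t_a)$, so that $t_a=e^{s+u\chi_a}$. Let $A$ be the conditional covariance matrix, so that $\Phi_{ab}=\sqrt{t_at_b}A_{ab}$. By \cite{GSV,PP},
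$$\partial\bar{\mathsf i}/\partial t_a=\tfrac12\E A_{aa},\qquad\partial\,\E A_{aa}/\partial t_b=-\E A_{ab}^2 .$$
The first identity of the lemma follows, and also
$$2\partial_u^2\bar{\mathsf i}=\E\Big[\sum_a\chi_a^2\Phi_{aa}-\sum_{a,b}\chi_a\chi_b\Phi_{ab}^2\Big],\qquad
\partial_s\bar{\mathsf a}=\E\Big[\sum_a\chi_a^2\Phi_{aa}-\sum_{a,b}\chi_a^2\Phi_{ab}^2\Big].$$
The difference of these is $\frac12\E\sum(\chi_a-\chi_b)^2\Phi_{ab}^2=\frac12\bar{\mathsf c}$.

Let $\hat\zeta=\E[\zeta\mid x+\zeta]$. Since $\Phi$ is also the conditional covariance of $\zeta$, we have $\tr X^2-\bar{\mathsf a}=\E|X\hat\zeta|^2$, with the norm of $P_{s,u}$. Moreover $\partial_w\log f=-P_{s,u}(\hat\zeta,w)$. Cauchy--Schwarz gives \eqref{eq:fisher}.
\end{proof}

Let $\rho_b^y$ be the image under $\exp_y^{-1}$ of the restriction of $\rho_b$ to a ball of fixed small radius about $y$. Put $S_{\gamma,u}=S(e^{uX_\gamma}\cdot,\cdot)$, which is the geodesic from $S$ to $\gamma^*S$. We evaluate $\mathsf i,\mathsf a,\mathsf c$ at $(\rho_b^y,e^sS_{\gamma,u}(y),X_\gamma(y))$ and set
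$$\mathcal A(s)=\sum_\gamma\pi(\gamma)\int_0^1(1-u)\int\mathsf a\,d\rho\,du,\qquad
\mathcal C(s)=\sum_\gamma\pi(\gamma)\int_0^1(1-u)\int\mathsf c\,d\rho\,du .$$
Let $\mathcal A_*$ be the value of $\mathcal A$ with $\tr X_\gamma^2$ in place of $\mathsf a$. The spatial scale is always $r=e^{-s/2}$.

To use Lemma \ref{lem:gauss} we need constant coefficients. Fix a finite partition of $N$ into pieces $D_j$, each relatively compact in a chart, such that the points within $\delta$ of their boundaries have $\rho$-measure $O(\delta)$. Boolean combinations of balls with almost any radii will do. Given $s$, cut each piece into \emph{cells} by a grid of side $r^{1/2}$. For suitable translates of the grids, the points within $r^{0.9}$ of another cell have measure $O(r^{0.4})$. To \emph{freeze} means two things. We replace $\rho_b^y$ by the restriction of $\rho_b$ to the cell $E_y$ of $y$, read in the chart and translated by $-y$. We also replace $S(y),X_\gamma(y)$ by their values at a marked point of that cell.

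\begin{lem}\label{lem:freeze}
There is $\beta>0$ such that freezing changes the $\rho$-integrals of $\mathsf i,\mathsf a,\mathsf c$ by $O(e^{-\beta s})$, uniformly for $u\in[0,1]$ and scale parameter in $[s,s+1]$. The same holds if the charts $\exp_y^{-1}$ are replaced by other charts centered at $y$, with the same derivative at $y$ and with uniform size and $C^2$ bounds.
\end{lem}

\begin{proof}
Put $w(b,y)=\rho_b(E_y\cap B(y,r))$. Cover $N$ by $O(r^{-d})$ sets of diameter less than $r$, each inside a cell. This shows $\int w^{-1}d\rho\le Cr^{-d}$. So $w\ge r^{2d+10}$ outside a set of measure $O(r^{d+10})$. In every version of the definitions, $\|\Phi\|\le Cr^{-2}$ and $|\log Z|\le|\log w|+C(1+|\zeta|^2)$. Hence this exceptional set contributes $O(r)$, and so does the event $|\zeta|>s$.

Otherwise $Z\ge r^C$, while the integrand is at most $e^{-s^4/4}$ where $|v|_P\ge s^2$. Up to $O(r)$, the three functions are thus determined by the part of the measure within $Crs^2$ of $y$, and they are $O(s^8)$. So the points within $r^{0.9}$ of another cell contribute $O(r^{0.4}s^8)$. For the remaining points, the relevant part of the measure lies in $E_y$. On it, the normalized coordinates $P^{1/2}v$ of any two versions differ by $O(rs^4+r^{\alpha/2}s^2)$, where $\alpha$ is the H\"older exponent of $S$. The exponents, the moments and the operators $X_\gamma$ therefore differ by a positive power of $r$.
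\end{proof}

\begin{thm}[Monotonicity formula]\label{thm:monotone}
As $s\to\infty$,
$$\mathcal A(s+1)-\mathcal A(s)+\frac12\int_s^{s+1}\mathcal C(s')\,ds'=O(e^{-\beta s}).$$
In particular $\int^\infty\mathcal C(s)\,ds<\infty$.
\end{thm}

\begin{proof}
The map $(D_y\gamma)^{-1}\circ\exp_{\gamma y}^{-1}\circ\gamma$ is a chart at $y$ with derivative the identity. By Lemma \ref{lem:freeze} and the invariance of $\rho$, the integrals of $\mathsf i$ at $u=1$ and at $u=0$ differ by $O(e^{-\beta s})$.

Now freeze, and apply Lemma \ref{lem:gauss} to the normalized restriction of $\rho_b$ to each cell. Normalizing changes $\mathsf i$ by a constant independent of $u$. In Taylor's formula between $u=0$ and $u=1$, the first order terms cancel after averaging over $\pi$, because $\sum\pi(\gamma)X_\gamma=0$. Thus
$$\sum_\gamma\pi(\gamma)\big(\bar{\mathsf i}|_{u=1}-\bar{\mathsf i}|_{u=0}\big)=\sum_\gamma\pi(\gamma)\int_0^1(1-u)\big(\tfrac12\partial_s\bar{\mathsf a}+\tfrac14\bar{\mathsf c}\big)\,du .$$
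Integrate over $[s,s+1]$, over the cells and over $b$, and undo the freezing. The last assertion follows because $\mathcal A\ge0$.
\end{proof}

\begin{prop}\label{prop:flat}
If almost every $\rho_b$ is non-atomic, then $\mathcal A(s)\ge\mathcal A_*-O(e^{-\beta s})$.
\end{prop}

\begin{proof}
For almost every $(b,y)$, we have $y\in\supp\rho_b$, and the integrand of $\mathcal C$ at $(b,y)$ is integrable in $s$ near infinity. Fix such a point and identify $(T_yN,S(y))$ with $\R^d$. Let $\tau_s$ be the probability measure proportional to $e^{-|v|^2/2}$ times the dilate of $\rho_b^y$ by $e^{s/2}$. Let $\mathcal L$ be the set of vague limit points of $\tau_s$ as $s\to\infty$.

\emph{Step 1: every nonzero $\tau\in\mathcal L$ is a multiple of a Dirac mass or of an isotropic Gaussian.} Let $\tau_{s_k}\to\tau$, and choose $s_0$ so that $P=e^{t}e^{uX_\gamma}\ge2$ for $t\ge s_0$ and $u\in[0,1]$. At the parameter $s_k+t$, the operator $\Phi$ is the covariance of $\tau_{s_k}$ tilted by
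$$\exp\big(P(\zeta,v)-\tfrac12(P-1)(v,v)\big).$$
This weight decays rapidly, so $\Phi$ converges to the corresponding operator for $\tau$. By Fatou's lemma the limit commutes with $X_\gamma$ for almost all $(u,t,\zeta)$ with $t\in[s_0,s_0+1]$. By continuity it does so for all of them. At $u=0$ it commutes with every $X_\gamma$, so it is scalar by Theorem \ref{thm:metric}(2).

The logarithmic Laplace transform $\psi$ of $e^{-(e^{s_0}-1)|v|^2/2}\tau$ therefore has Hessian $\phi\cdot\mathrm{Id}$ for some function $\phi$. For $a\ne b$ we get $\partial_a\phi=\partial_b(\partial_a\partial_b\psi)=0$. As $d\ge2$, the function $\phi$ is constant. So $\psi$ is quadratic, and Step 1 follows.

\emph{Step 2: if $\mathcal L$ contains a nonzero multiple of a Gaussian, then $\tau_s$ converges to the standard Gaussian $g$.} We have $\tau_{s+t}=\Theta_t\tau_s$, where $\Theta_t$ dilates by $e^{t/2}$, multiplies by $e^{-(1-e^{-t})|v|^2/2}$ and normalizes. For $t>0$, this map is vaguely continuous on nonzero measures of mass at most one, jointly in $t$. Moreover $\Theta_t\tau\to g$ as $t\to\infty$ for every Gaussian $\tau$, uniformly when the mean and the logarithm of the variance are bounded. Hence $g\in\mathcal L$.

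Choose a compact vague neighborhood $\mathcal V$ of $g$ containing neither $0$ nor a multiple of a Dirac mass. Then $\mathcal L\cap\mathcal V$ consists of multiples of Gaussians with bounded parameters. Some $\Theta_t$ therefore maps it into the interior of $\mathcal V$. By compactness, for all large $s$, if $\tau_s\in\mathcal V$ then $\tau_{s+t}\in\mathcal V$. So $\tau_s$ remains in $\mathcal V$ along an arithmetic progression of step $t$. Its limit set along the progression is a subset of $\mathcal L\cap\mathcal V$ that $\Theta_t$ maps onto itself, so it is $\{g\}$. Continuity of $\Theta$ gives $\tau_s\to g$.

\emph{Step 3: the set $F$ of points where $\mathcal L$ consists of multiples of Dirac masses, including $0$, is null.} Fubini's theorem and a covering argument give
$$\int\frac{\rho_b(B(y,Kr))}{\rho_b(B(y,r))}\,d\rho\le CK^d\qquad(K\ge1).$$
Summing over annuli, we get $\int\tau_s(B(0,c_0))^{-1}d\rho\le C$ for any fixed $c_0>0$. Take $c_0$ small, and put
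$$G_r=\log\frac{\rho_b(B(y,2r))}{\rho_b(B(y,r))}.$$
At a point of $F$, we have $G_r\to0$ along any sequence on which $\tau_s(B(0,c_0))$ is bounded below, since the limiting Dirac mass lies in the closure of that ball. So $G_r\to0$ in measure on $F$. As $\int e^{G_r}d\rho\le C$, we get $\int_FG_r\,d\rho\to0$. Summing over dyadic $r$ and using Fatou's lemma shows that
$$\liminf_{r\to0}\frac{\log\rho_b(B(y,r))}{\log r}=0\quad\text{almost everywhere on }F.$$
On the other hand, $\int\rho_b\times\rho_b\,d\mathbf m$ is invariant and does not charge the diagonal. Lemma \ref{lem:drift} gives $\int\rho_b(B(y,r))\,d\rho\le Cr^\kappa$. By Borel--Cantelli, the lower limit above is positive almost everywhere. So $F$ is null.

Thus $\tau_s\to g$ almost everywhere, and then $\Phi\to\mathrm{Id}$. Fatou's lemma gives $\liminf\mathcal A(s)\ge\mathcal A_*$. By Theorem \ref{thm:monotone}, $\mathcal A(s)\ge\mathcal A(s+j)-O(e^{-\beta s})$ uniformly in $j\in\mathbb N$. Let $j\to\infty$.
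\end{proof}

\begin{prop}\label{prop:volume}
If almost every $\rho_b$ is non-atomic, then $\rho=\mathbf m\times\vol$.
\end{prop}

\begin{proof}
Let $\varphi_r$ be the Gaussian density of variance $r^2$ in a chart. Freeze, and apply \eqref{eq:fisher} in each cell. Convolving further does not increase the left side of \eqref{eq:fisher}. So, for a large constant $C_0$, the bound holds with $\varphi_{C_0r}$ in place of the law of $\zeta$. By Theorem \ref{thm:metric}(2), $\sum\pi(\gamma)X_\gamma^2\ge c$. Hence every unit vector has the form $\sum\pi(\gamma)X_\gamma w_\gamma$ with bounded $w_\gamma$. Sum over the cells, and use Cauchy--Schwarz, Lemma \ref{lem:freeze} and Proposition \ref{prop:flat}. This gives
$$\int\big\|\nabla(\rho_b|_{D_j}*\varphi_{C_0r})\big\|_{L^1}\,d\mathbf m\le Cr^{\beta-1},$$
where we may assume $\beta<1$.

The heat equation gives $\|\partial_r(\nu*\varphi_r)\|_{L^1}\le C\|\nabla(\nu*\varphi_{r/2})\|_{L^1}$. Hence the smoothed measures converge in $L^1$ at the rate $r^\beta$, after integration in $b$. So $\rho_b=f_b\vol$ for a density $f_b$. Put
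$$g_b(z)=\delta^{-d}\int_{B(z,2\delta)}|f_b(z)-f_b(z')|\,dz',\qquad\omega(\delta)=\iint g_b\,d\vol\,d\mathbf m .$$
The two estimates just obtained give $\omega(\delta)\le C\delta^\beta$. Also $|f_b(z)-f_b(z')|\le C(g_b(z)+g_b(z'))$ whenever $\dist(z,z')\le\delta$.

Apply Lemma \ref{lem:chain} on $N$ with $p=m$, and put $x_j=x+v_1+\dots+v_j$. We have $f_{\gamma b}\circ\gamma=f_b$. So for almost every $(b,x)$, with probability at least $1/2$,
$$|f_b(x+v)-f_b(x)|\le C\sum_j\big(g_{\gamma_jb}(\gamma_jx_{j-1})+g_{\gamma_jb}(\gamma_jx_j)\big).$$
Take expectations and integrate, using \eqref{eq:multiplicity} and the invariance of $\mathbf m\times\vol$. Averaging over $v$ in finitely many charts gives $\omega(c\delta^{1-\varepsilon})\le C\omega(\delta)$. Hence $\omega(\delta)\le C\omega(\delta')$ for some $\delta'\le\delta^{1+\varepsilon}$, whenever $\delta$ is small. Iterating $j$ times gives $\omega(\delta)\le C^{j+1}\delta^{\beta(1+\varepsilon)^j}$, which tends to $0$. So $f_b$ is locally constant, and it equals $1$ because $N$ is connected.
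\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
The function $(b,y)\mapsto\rho_b(\{y\})$ is invariant, hence almost everywhere constant. If the constant is positive, it is $1/q$ for an integer $q$. If it is zero, Proposition \ref{prop:volume} applies.
\end{proof}

\section{Studying Finite Fibers}\label{sec:finite}

This section proves the following theorem. Its factors need not be connected.

\begin{thm}\label{thm:smooth}
Let $M$ and $N$ be finite products of $\Gamma$-manifolds that are uniformly expanding in all dimensions, and let the factors of $M$ satisfy \eqref{star}. Let $\rho$ be an ergodic invariant probability measure on $M\times N$ that projects to $\vol$, with conditional measures uniform on $q$-point sets $H(x)$. Then there is an open invariant set $\Omega\subset M$ of full volume on which $H$ agrees almost everywhere with an equivariant map that is locally given by $q$ disjoint $C^\infty$ graphs. If $q=1$, then $\Omega=M$.

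Each block of the derivative of these graphs, from a factor of $M$ to a factor of $N$, is either identically zero or invertible and uniformly bounded together with its inverse.
\end{thm}

Write $N\subset\R^D$. Fix an invariant conull set $M_0$ on which $H(\gamma x)=\gamma H(x)$ for all $\gamma$. Let $W(x,x')$ be the least number $t$ for which some bijection $H(x)\to H(x')$ moves points by at most $t$. Let $\sigma(x)$ be the minimum of $1$ and the distances between distinct points of $H(x)$. Then $|\sigma(x)-\sigma(x')|\le2W(x,x')$. All exceptional sets below are understood to contain $M\setminus M_0$.

\begin{lem}\label{lem:holder}
There are $\alpha_0\in(0,1)$ and $\beta>0$ such that, for small $\delta$, we have $\vol\{\sigma<\delta\}\le\delta^\beta$, and there is a set $Z$ of volume at most $\delta^\beta$ such that $W(z,z')\le\delta^{\alpha_0}$ whenever $z,z'\notin Z$ and $\dist(z,z')\le\delta$.
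\end{lem}

\begin{proof}
Let $\mathcal P\phi=\sum\mu(\gamma)\phi\circ\gamma$ on $L^2(M)$. We claim that there is $\vartheta<1$ with $\limsup\|\mathcal P\phi_j\|\le\vartheta\limsup\|\phi_j\|$ for every weakly null sequence. Otherwise, a diagonal argument gives weakly null unit vectors with $\|\mathcal P\phi_j\|\to1$. Since $\mu(1)>0$, it follows that $\|\phi_j\circ\gamma-\phi_j\|\to0$ for every $\gamma$.

By \cite{Gerard}, along a subsequence there is a probability measure $\eta$ on $S^*M$ such that, for every classical pseudodifferential operator $A$ of order zero, $\langle A\phi_j,\phi_j\rangle$ converges to the $\eta$-integral of the principal symbol. Principal symbols transform by the cotangent action, so $\eta$ is invariant. Restricting to covectors with nonzero component in a suitable factor contradicts \eqref{star}.

The normalized indicator functions of sets whose volume tends to zero are weakly null. Hence, for large fixed $n$, every set $Z$ of small enough volume satisfies
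$$\vol Z^*\le\tfrac12\vol Z,\qquad\text{where }Z^*=\{\mathcal P^n1_Z\ge1/4\}.$$
Let $C_n>1$ be a Lipschitz constant for words of length $n$ on $M$ and on $N$. The inclusion $\{\sigma<\delta\}\subset\{\sigma<C_n\delta\}^*$ proves the first assertion.

By Lemma \ref{lem:drift}, we may choose $n$ and $\eta_0>0$ so that any $z,z'\in M_0$ satisfy $W(\gamma z,\gamma z')\ge\min\{\eta_0,2W(z,z')\}$ with probability at least $3/4$. Suppose that $W\le t<\eta_0$ for all pairs outside $Z$ at distance at most $\delta$. If $z,z'\notin Z^*$, then both images avoid $Z$ with probability more than $1/2$. Hence $W\le t/2$ for all pairs outside $Z^*$ at distance at most $\delta/C_n$. Lusin's theorem provides a first small set $Z$, and iteration finishes the proof.
\end{proof}

The next proposition is the source of all further regularity. Along a direction contracted by a word $\gamma$, a difference of $H$ is small in the norm pulled back by $\gamma$. Differences commute, so a mixed difference is small in many such norms at once, and is therefore small.

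Fix $k\ge2$ and $C_1\ge1$. We say that $H$ is \emph{$(\delta,s,\sigma_0)$-approximable off $Z$} if the following holds. For each $z\notin Z$ with $\sigma(z)\ge\sigma_0$, there are maps $p_1,\dots,p_q\colon\overline B(z,\delta)\to\R^D$ of $C^k$ norm at most $C_1$ such that, for each $z'\in\overline B(z,\delta)\setminus Z$, the points of $H(z')$ can be numbered so that the $a$th is within $C_1\delta^s$ of $p_a(z')$.

\begin{prop}\label{prop:key}
Given $k\ge2$ and $0<\alpha\le1$, there are $K>k$, $\varepsilon\in(0,1/2)$ and $\eta>0$ with the following property. Fix a chart and $C_1$, and let $\delta$ be small. Suppose that $H$ is $(\delta,s,\sigma_0)$-approximable off $Z$, where $\alpha\le s\le k-1$ and $\delta^{2\alpha/3}\le\sigma_0\le\eta$. Then for each $|v|\le\delta^{1-\varepsilon}$ there is a set $E$ of measure at most $C\vol Z$ such that, for $x\notin E$ with $\sigma(x)\ge\sigma_0$:
\begin{enumerate}
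\item $W(x,x+lv)\le\delta^{0.9\alpha}$ for $0\le l\le K$;
\item for each $y\in H(x)$, the points $y_l\in H(x+lv)$ nearest to $y$ satisfy
$$\Big|\sum_{l=0}^K(-1)^l\binom Kly_l\Big|\le\delta^s.$$
\end{enumerate}
\end{prop}

\begin{proof}
Take $\lambda$ and $m$ that work for both $M$ and $N$. Put $\theta=\alpha/(100k)$ and $K=m^2k$. Enlarge $\Lambda$ so that it controls $C^k$ norms on both manifolds, and define $n,\varepsilon$ by \eqref{eq:parameters}.

Draw an $m\times m$ array of independent elements $\gamma_{ij}$ with law $\mu^{(n)}$. Lemma \ref{lem:chain}, applied to each row with $p=m^3k$, gives vectors $v_{ij}$. For $c\in\{0,\dots,mk\}^{m\times m}$ put $x_c=x+\sum c_{ij}v_{ij}$. Let $E$ be the set of $x$ for which, with probability at least $1/4$, some $\gamma_{ij}x_c$ lies in $Z$. The bound \eqref{eq:multiplicity} applies equally to the whole array, so $E$ has measure at most $C\vol Z$.

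Let $x\notin E$ and $\sigma(x)\ge\sigma_0$. If $\eta$ is small, Lemmas \ref{lem:drift}--\ref{lem:chain} show that the following hold together with probability at least $1/2$:
\begin{itemize}
\item every row satisfies the conclusion of Lemma \ref{lem:chain};
\item $\sigma(\gamma_{ij}x)\ge2\sigma_0$ for all $i,j$;
\item for all $y\in H(x)$, all $j_1,\dots,j_m$ and all $w\in T_yN$,
\begin{equation}\label{eq:transversal}
\max_i|\gamma_{ij_i}w|\ge\tfrac12e^{\lambda n}|w| .
\end{equation}
\end{itemize}
So we can fix an array with these properties for which no $\gamma_{ij}x_c$ lies in $Z$.

We claim that $W(x,x_c)\le C\delta^{\alpha-\theta}$ for all $c$, and argue by induction on $\sum c_{ij}$. If the bound holds at $x_c$, then $\sigma(\gamma_{ij}x_c)\ge2\sigma_0-C\delta^{\alpha-2\theta}\ge\sigma_0$. Approximability at $\gamma_{ij}x_c$ bounds $W$ between the images of $x_c$ and $x_c+v_{ij}$ by $C\delta^\alpha$. Applying $\gamma_{ij}^{-1}$ completes the step. Each row of vectors sums to $v$, so the points $x+lv$ are among the $x_c$. This proves (1).

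Fix $y\in H(x)$, and let $h(x_c)$ be the point of $H(x_c)$ nearest to $y$. It is the only point of $H(x_c)$ within $\sigma_0/3$ of $y$. Write $\Delta_wh=h(\cdot+w)-h$. Consider a progression $z_l=z+lv_{ij}$, $0\le l\le k$, among the $x_c$, and put $\gamma=\gamma_{ij}$. One of the maps $p$ attached to $\gamma z$ satisfies
$$e_l:=\gamma h(z_l)-p(\gamma z_l)=O(\delta^s)\qquad(0\le l\le k).$$
Indeed, choose $p$ for $l=0$. The point of $H(\gamma z_l)$ assigned to $p$ pulls back to within $C\delta^{\alpha-\theta}$ of $y$, so it is $\gamma h(z_l)$.

Let $G$ be the nearest point retraction onto $N$ followed by $\gamma^{-1}$. Both $\gamma h(z_l)$ and $p(\gamma z_l)$ lie within $C\delta^{\alpha-2\theta}$ of $\gamma y$. Hence
$$h(z_l)=G(p(\gamma z_l))+D_{\gamma y}G(e_l)+O(\delta^{s+\alpha-3\theta}).$$
The $k$th derivative of $t\mapsto G(p(\gamma(z+tv_{ij})))$ is $O(\delta^{k-(2k+1)\theta})$. Since $s\le k-1$, we obtain
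\begin{equation}\label{eq:onedirection}
\Delta_{v_{ij}}^kh(z)=w+O(\delta^{s+\alpha/2}),\qquad w\in T_yN,\quad|\gamma_{ij}w|\le C\delta^s .
\end{equation}

For each $i$, the operator $\Delta_v$ is a sum over $j$ of translates of $\Delta_{v_{ij}}$. Each term in the expansion of its $mk$th power contains some $\Delta_{v_{ij}}^k$. Multiplying over $i$, we write $\Delta_v^Kh(x)$ as a bounded integer combination of terms
$$a=\Delta_{v_{1j_1}}^k\cdots\Delta_{v_{mj_m}}^kh(z),$$
which involve only points $x_c$. These operators commute, so $a$ has the form \eqref{eq:onedirection} for each of the $m$ words $\gamma_{ij_i}$. Its orthogonal projection $a'$ to $T_yN$ therefore satisfies $|a-a'|\le C\delta^{s+\alpha/2}$, and $|\gamma_{ij_i}a'|\le C\delta^s$ for every $i$. By \eqref{eq:transversal}, $|a'|\le C\delta^{s+2\varepsilon}$. This proves (2).
\end{proof}

We need to pass from estimates for each fixed displacement to estimates off a single set. Fix finitely many charts containing $\overline B(0,3)$ whose unit balls cover $M$. There is a constant $C_0$ with the following property.

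\begin{lem}\label{lem:average}
Let $\mathcal B\subset M\times M$ be symmetric and measurable, and let $\delta$ be small. Suppose that in each of these charts, and for all $|v|\le C_0\delta$, the set $\{|x|<3/2:(x,x+v)\in\mathcal B\}$ has measure at most $t$. Then there is a set $Z$ of volume at most $Ct$ such that any $z,z'\notin Z$ at distance at most $\delta$ admit $z''\in M_0$ with $(z,z'')\notin\mathcal B$ and $(z',z'')\notin\mathcal B$.
\end{lem}

\begin{proof}
Let $Z$ consist of the points $z$ whose $\mathcal B$-neighbors in $B(z,2\delta)$ have volume at least a third of the smallest volume of a $\delta$-ball. Fubini's theorem bounds $\vol Z$. Then choose $z''$ in $B(z,\delta)$.
\end{proof}

\begin{lem}\label{lem:derivative}
There is a measurable family of linear maps $L(x,y)\colon T_xM\to T_yN$, defined $\rho$-almost everywhere, with $L(\gamma x,\gamma y)=D_y\gamma\circ L(x,y)\circ(D_x\gamma)^{-1}$. There are also a measurable labelling $H=\{h_1,\dots,h_q\}$ and $c,\beta>0$ such that, in any of the fixed charts and for small $v$,
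$$|h_a(x+v)-h_a(x)-L(x,h_a(x))v|\le|v|^{1+c}$$
for all $x$ outside a set of measure at most $|v|^\beta$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:holder}, a small negative power of $\sigma$ is integrable. By Fubini's theorem, there is then a unit linear functional on $\R^D$ for which the least gap between its values on $H(x)$ also has an integrable negative power. Label the points of $H(x)$ in increasing order of this functional. When $W(x,x')$ is less than half the gap at $x$, the labels agree with the nearest point matching.

Write $F_v\prec|v|^s$ if for each $s'<s$, in each chart, there is $\beta>0$ such that $|F_v|\le|v|^{s'}$ outside a set of measure $|v|^\beta$ for all small $v$. With $h=(h_1,\dots,h_q)$, Lemma \ref{lem:holder} gives $\Delta_vh\prec|v|^{\alpha_0}$.

Suppose that $\Delta_vh\prec|v|^s$, where $\alpha_0\le s\le1$. For $\alpha_0/2\le s'<s$, Lemma \ref{lem:average} makes $H$ approximable with exponent $s'$, by constant maps, off a set of polynomially small volume. Apply Proposition \ref{prop:key} with $k=2$, $\alpha=\alpha_0/2$, $\sigma_0=\delta^{\alpha/2}$ and $|v|=\delta^{1-\varepsilon}$. It gives $\Delta_v^Kh\prec|v|^{s/(1-\varepsilon)}$.

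We lower the order by Marchaud's argument. The operator $\Delta_v^j-2^{-j}\Delta_{2v}^j$ is a fixed combination of translates of $\Delta_v^{j+1}$. Iterate this identity until the step reaches $|v|^t$, for small $t>0$, and use that $h$ is bounded. We find that $\Delta_v^{j+1}h\prec|v|^s$ implies $\Delta_v^jh\prec|v|^{\min(s,j)}$. Repeating the argument finitely many times gives $\Delta_vh\prec|v|$, and then $\Delta_v^2h\prec|v|^{1/(1-\varepsilon)}$.

Since $\Delta_v=2\Delta_{v/2}+\Delta_{v/2}^2$, Borel--Cantelli shows that $2^i\Delta_{2^{-i}v}h$ converges almost everywhere. Its limit $L_v$ satisfies $\Delta_vh-L_v\prec|v|^{1/(1-\varepsilon)}$. The identity
$$(\Delta_{u+v}-\Delta_u-\Delta_v)h(x)=\Delta_{(u+v)/2}^2h(x)-\Delta_{(u-v)/2}^2h(x+v)$$
shows that $v\mapsto L_v$ is additive. It is continuous in measure at $0$, hence linear. This gives the stated estimate.

By Fubini's theorem and Borel--Cantelli, $L(x,h_a(x))$ is the approximate derivative of $h_a$ at almost every $x$. It is therefore independent of the chart and tangent to $N$. The measurable permutation relating $\gamma h(x)$ to $h(\gamma x)$ is approximately constant at almost every point. So the chain rule gives equivariance.
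\end{proof}

\begin{lem}\label{lem:bounded}
Each block of $L$ is either zero almost everywhere, or essentially bounded and invertible with constant $|\det|$.
\end{lem}

\begin{proof}
If $F$ is measurable and $F\circ\gamma-F$ is bounded, then $\int(F\circ\gamma-F)\,d\rho=0$, as one sees by truncating $F$. Let $A$ be a block. It is equivariant, so its rank $j$ is constant. If $j\ge1$, then $\wedge^jA=w\otimes\xi$ with $w$ and $\xi$ decomposable. Unless both factors have dimension $j$, the bound \eqref{eq:UE} gives $F=\log\|\wedge^jA\|$ a positive mean increment, which is impossible.

So suppose that $A$ is invertible between factors of dimension $d$. Then $|\det A|$ is invariant, hence constant. For large $T$ put
$$F=\max_{0\le j\le d}\Big(\log\|\wedge^jA\|-\frac jd\log|\det A|-Tj(d-j)\Big)\ge0 .$$
Where $F>0$, the maximum occurs at some $0<j<d$. Comparing with $j\pm1$ shows that the $j$th singular value of $A$ is at least $e^{2T}$ times the next. Hence $\wedge^jA/\|\wedge^jA\|$ is within $e^{-2T}$ of $w\otimes\xi$, for some unit decomposable $w$ and $\xi$. Choose $n$ large using \eqref{eq:UE}, and then $T$ large. We get $\E_nF\circ\gamma\ge F+1$ where $F>0$, and trivially $\E_nF\circ\gamma\ge F$ where $F=0$. Thus $F=0$ almost everywhere, and the term $j=1$ bounds $\|A\|$.
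\end{proof}

So far every estimate has allowed an exceptional set. We now remove it.

\begin{lem}\label{lem:lipschitz}
Outside a null set, $W(z,z')\le C\dist(z,z')$ whenever $\dist(z,z')\le c\,\sigma(z)^2$.
\end{lem}

\begin{proof}
Take $K,\varepsilon$ from Proposition \ref{prop:key} with $k=2$ and $\alpha=1$, and define $\varepsilon'$ by $1+\varepsilon'=1/(1-\varepsilon)$. Let $A-1$ bound $L$ in the fixed charts. Call $(x,v)$ a \emph{defect} if
$$|x|+|v|<2,\qquad\sigma(x)\ge|v|^{1/2},\qquad W(x,x+v)>(A+|v|^{\varepsilon'/2})|v| .$$
Let $b(r)$ be the supremum, over these charts and over $0<|v|\le r$, of the measure of the set of such $x$. Lemmas \ref{lem:derivative} and \ref{lem:bounded} give $b(r)\le r^\beta$ for small $r$.

Apply Lemma \ref{lem:average} to the pairs with $\max(\sigma(z),\sigma(z'))\ge(C_0\delta)^{1/2}$ and $W(z,z')>(A+1)C_0\delta$. We get a set $Z_\delta$ of volume at most $Cb(C_0\delta)$ such that
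\begin{equation}\label{eq:lip}
W(z,z')\le C\delta\quad\text{if }z,z'\notin Z_\delta,\ \dist(z,z')\le\delta,\ \sigma(z)\ge\sigma_0:=2(C_0\delta)^{1/2}.
\end{equation}
In particular, $H$ is $(\delta,1,\sigma_0)$-approximable off $Z_\delta$.

Fix an integer $J>K$ with $J^\beta\ge2(K+1)$. By Carath\'eodory's theorem, the mean of a polynomial of degree less than $K$ over $\{0,\dots,J-1\}$ equals a fixed convex combination $\sum t_i$ of its values at $K$ nodes $l_1,\dots,l_K$ in that set. The functional
$$y_J-y_0-J\sum_it_i(y_{l_i+1}-y_{l_i})$$
then vanishes on polynomial sequences of degree less than $K$. So it is a combination of $K$th differences, and every sequence satisfies
\begin{equation}\label{eq:quadrature}
|y_J-y_0|\le J\max_i|y_{l_i+1}-y_{l_i}|+C_J\max_{l\le J-K}|\Delta^Ky_l| .
\end{equation}

Let $v$ be small, put $\delta=|v|^{1+\varepsilon'}$, and take $E$ from Proposition \ref{prop:key}. Suppose that $(x,Jv)$ is a defect and that no $x+lv$ with $0\le l\le J$ lies in $E$. By induction, part (1) of the proposition gives $W(x,x+lv)\le l\delta^{0.9}$ and $\sigma(x+lv)\ge|v|^{1/2}\ge\sigma_0$. So the nearest point matchings between these fibers are consistent. Part (2) and \eqref{eq:quadrature} give
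$$W(x,x+Jv)\le J\max_iW\big(x+l_iv,\,x+(l_i+1)v\big)+C_J|v|^{1+\varepsilon'} .$$
For small $v$, it follows that one of the $K$ pairs $(x+l_iv,v)$ is a defect. We have proved that, for all $r$ below some $r_0$,
$$b(Jr)\le Kb(r)+C_J'\,b(C_0r^{1+\varepsilon'}).$$

Let $b_*=\sup_{r\le Jr_0}r^{-\beta}b(r)$, which is finite. If $r_0$ is small enough, the last inequality gives $b(Jr)\le(K+1)b_*r^\beta\le\frac12b_*(Jr)^\beta$. Hence $b_*=0$. The sets $Z_\delta$ are therefore null, and \eqref{eq:lip} for dyadic $\delta$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Let $\Omega$ be the largest open set on which $H$ agrees almost everywhere with a continuous map into $q$-point sets. It is invariant, and the continuous version of $H$ is equivariant on it. By Lemma \ref{lem:lipschitz}, $\Omega$ contains $B(z,c\sigma(z)^2)$ for almost every $z$, and the sheets of $H$ are locally Lipschitz. So $\Omega$ has full volume, and the sets $\{z\in\Omega:\sigma(z)\ge\sigma_0\}$ are compact. If $q=1$, then $\sigma=1$ and $\Omega=M$.

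Fix $k$, and suppose that the sheets are locally $C^s$, where $1\le s\le k-1$. Here $s=1$ means Lipschitz, and otherwise we take $s$ non-integral. For each small fixed $\sigma_0$, Taylor polynomials make $H$ $(\delta,s,\sigma_0)$-approximable off the null set $M\setminus\Omega$. Proposition \ref{prop:key} with $\alpha=1$ gives
$$|\Delta_v^Kh(x)|\le|v|^{s/(1-\varepsilon)}$$
for each local sheet $h$ and all small $v$. This holds almost everywhere on $\{\sigma>\sigma_0\}$, and hence everywhere there by continuity. By the characterization of H\"older spaces through finite differences \cite{Triebel}, the sheets are locally $C^{s'}$ for every $s'<\min\{k,s/(1-\varepsilon)\}$. Since $\varepsilon$ depends only on $k$, finitely many repetitions give $C^{k-1}$. As $k$ is arbitrary, the sheets are smooth. Their derivative is $L$, so the last assertion follows from Lemma \ref{lem:bounded} and continuity.
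\end{proof}

\section{Proving the Classification}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $V\subset TQ$ be an invariant $\nu$-measurable subbundle. Filter it by its intersections with the bundles $TM_1\oplus\dots\oplus TM_i$. The $i$th quotient is equivariantly isomorphic to a subbundle of $TM_i$ over $Q$. The sum of its exponents is nonnegative, by \eqref{eq:UE} or by the invariance of volume. So the sum on $V$ is nonnegative, and Theorem A shows that $\nu$ is invariant.

Choose a maximal set $I$ such that $\nu$ projects to the product volume on $M=\prod_{i\in I}M_i$. For $j\notin I$, apply Theorem \ref{thm:relative} to the projection of $\nu$ to $M\times M_j$. By maximality, this projection has finite fibers over $M$. Hence $\nu$ itself has finite fibers over $M$, and by ergodicity its conditional measures are uniform on $q$ points for some $q$.

If $I$ is empty or is the whole index set, there is nothing more to prove. Otherwise apply Theorem \ref{thm:smooth} with $N=\prod_{j\notin I}M_j$, and put $Y=\{(x,y):x\in\Omega,\ y\in H(x)\}$.
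\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disjoint}]
The volume of each factor is ergodic, by Proposition \ref{prop:volume} applied to its normalized restriction to an invariant set. So the ergodic components of a joining are joinings, and we may assume that the joining is ergodic.

Suppose that $j\notin I$. If every $\partial x_j/\partial x_i$ vanished, then $x_j$ would take only countably many values on $Y$, which is impossible for a joining. So one of these derivatives is a bounded conjugacy, with bounded inverse, between the derivative cocycles of $M_i$ and $M_j$. Their Lyapunov spectra then agree, contrary to the hypothesis. Hence $I$ is the whole index set.
\end{proof}

The remaining corollary needs one more fact, which we prove by the argument of Benoist and Quint \cite{BQ}.

\begin{lem}\label{lem:closed}
Every proper closed invariant subset $\Sigma$ of $M_1$ is finite.
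\end{lem}

\begin{proof}
First, there are only countably many finite orbits. Indeed, if two distinct points are fixed by a subgroup of index $t$, then the orbit of the pair has at most $t$ elements. Applying Lemma \ref{lem:drift} to the uniform measure on this orbit bounds their distance below in terms of $t$. So each subgroup of finite index fixes finitely many points, and $\Gamma$ has countably many such subgroups.

Suppose that $\Sigma$ contains distinct points $x_1,x_2,\dots$. Let $\nu_k$ be a limit of Ces\`aro averages of the walk started at $x_k$, and let $\nu$ be a limit of the $\nu_k$. If $O$ is a finite orbit, then $x_k\notin O$ for large $k$. Lemma \ref{lem:drift} then gives $\nu_k\{\dist(\cdot,O)<\eta\}\le C|O|\eta^\kappa$, so $\nu(O)=0$. By Theorem \ref{thm:main} with one factor, the stationary measure $\nu$ is the volume. But $\nu$ is supported on $\Sigma$, a contradiction.
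\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cover}]
By Theorems \ref{thm:relative} and \ref{thm:smooth}, the joining is the lift of volume to a finite covering $Y\to\Omega\subset M_1$. The complement of $\Omega$ is finite by Lemma \ref{lem:closed}. Punctured balls of dimension at least three are simply connected. So, after adding finitely many points, the covering extends to a covering $\widetilde M\to M_1$.

The action on $Y$ extends to $\widetilde M$, and it is smooth there because it covers the action on $M_1$. Both uniform expansion and \eqref{star} pass to $\widetilde M$, and its volume is ergodic. Apply Theorem \ref{thm:smooth} with $q=1$ to the graph of the second projection $Y\to M_2$. This projection extends to a smooth equivariant map on $\widetilde M$. It sends volume to volume, so its derivative is not identically zero, and is therefore invertible everywhere. A local diffeomorphism from a closed manifold to a connected one is a finite covering.
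\end{proof}

\begin{thebibliography}{99}

\bibitem{BZ} T. B\'enard and Z. Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Stationary measures and invariant subsets of homogeneous spaces} (II), J. Amer. Math. Soc. 26 (2013); (III), Ann. of Math. 178 (2013).

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999, Chapter II.10.

\bibitem{BEFRH} A. Brown, A. Eskin, S. Filip and F. Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, arXiv:2502.14042.

\bibitem{BEFRH2} A. Brown, A. Eskin, S. Filip and F. Rodriguez Hertz, \emph{Absolute continuity of invariant measures for random diffeomorphisms}, arXiv:2610.22654.

\bibitem{BRH} A. Brown and F. Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017).

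\bibitem{Chung} P. N. Chung, \emph{Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces}, preprint, 2020.

\bibitem{Corlette} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).

\bibitem{DD} J. DeWitt and D. Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, arXiv:2503.06855.

\bibitem{DK} D. Dolgopyat and R. Krikorian, \emph{On simultaneous linearization of diffeomorphisms of the sphere}, Duke Math. J. 136 (2007).

\bibitem{ES} R. Elliott Smith, \emph{Uniformly expanding random walks on manifolds}, Nonlinearity 36 (2023), 5955--5972.

\bibitem{Gerard} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations 16 (1991).

\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u, \emph{Mutual information and minimum mean-square error in Gaussian channels}, IEEE Trans. Inform. Theory 51 (2005).

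\bibitem{Hochman} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).

\bibitem{Journe} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem{PP} M. Payar\'o and D. Palomar, \emph{Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels}, IEEE Trans. Inform. Theory 55 (2009).

\bibitem{Ratner} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).

\bibitem{Sturm} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003).

\bibitem{Triebel} H. Triebel, \emph{Theory of function spaces}, Birkh\"auser, 1983.

\end{thebibliography}

\end{document}
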